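# Uniqueness of tangent cones for Yang–Mills connections with non-isolated singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** B. Yang proved that a Yang–Mills connection with an isolated singularity and quadratic curvature growth has a unique tangent cone, and asked about singularities along submanifolds or subvarieties. We treat singular sets of every dimension $m\le n-5$. We prove uniqueness, with a logarithmic rate and no integrability assumption, outside a nowhere dense set of Hausdorff dimension at most $m-1$. The case $m=0$ is Yang's theorem. We also prove a version for stationary connections whose singular set has no assumed structure.

## 1. Introduction

Let $(M^n,g)$ be a Riemannian manifold, $G$ a compact Lie group, and $S\subset M$ a closed set of measure zero. Let $A$ be a smooth Yang–Mills connection, with curvature $F$, on a principal $G$-bundle over $M\setminus S$. The bundle need not extend over $S$.

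In a chart in which $g(p)$ is Euclidean, let $A_{p,\rho}$ be the pullback of $A$ by $X\mapsto p+\rho X$. Write $F_{p,\rho}$ for its curvature and $\mu_{p,\rho}=|F_{p,\rho}|^2dX$. Subsequential limits of $A_{p,\rho}$ and $\mu_{p,\rho}$ as $\rho\to0$ are *tangent cones* and *tangent measures* at $p$.

### Previous results

- Yang [Y] proved that the tangent cone is unique if $n\ge5$, $S=\{p\}$ and $|F|\le C\operatorname{dist}(\cdot,p)^{-2}$. The rate is $|\log\rho|^{-\alpha}$, and $\rho^\alpha$ if the cone is integrable. He raised the case of submanifolds and subvarieties, noting that his method does not directly apply.
- Caniato and Parise [CP] replaced the curvature bound by non-concentration hypotheses, for almost minimizing and $\omega$-ASD connections. Their tangent cone must still have an isolated singularity.
- For admissible Hermitian Yang–Mills connections on Kähler manifolds, Chen and Sun [CS] proved uniqueness at every point, by complex-geometric methods. See also [JSW].
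- For stationary connections, Wang [W] proved that the singular strata are rectifiable. This does not give uniqueness of tangent cones.
- For energy minimizing maps into analytic targets, Simon [S2] proved uniqueness at $\mathcal H^m$-almost every point of the top, $m$-dimensional, stratum.

I know of no earlier uniqueness theorem for general Yang–Mills connections whose tangent cones have non-isolated singularities.

### New results

Let $L\subset\mathbb R^n$ be an $m$-dimensional subspace, and put $k=n-m$. Write $X=(y,x)\in L\oplus L^\perp$, $r=|x|$ and $\pi(X)=x/r$. A *cylinder* with *axis* $L$ is a connection $\pi^*\Gamma$, where the *link* $\Gamma$ is a smooth Yang–Mills connection over $\mathbb S^{k-1}$. The link is *integrable* if each of its Jacobi fields in Coulomb gauge is tangent to a path of Yang–Mills connections.

**Definition.** $A$ is *$m$-cylindrical at $p$* if there are a cylinder $\pi^*\Gamma$ with $m$-dimensional axis $L$ and a number $\alpha>0$ with the following property. For each open $U\Subset\mathbb R^n\setminus L$ and all small $\rho$, the connection $A_{p,\rho}$ is defined on $U$, and in a suitable gauge
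$$\|A_{p,\rho}-\pi^*\Gamma\|_{C^l(U)}\le C_{U,l}|\log\rho|^{-\alpha}\qquad\text{for all }l.\tag{1.1}$$

In particular, the tangent cone at such a point is unique. The definition is independent of the chart, since a change of chart alters $A_{p,\rho}$ by an isometry and a diffeomorphism $O(\rho)$-close to the identity.

Let $\Theta(p)$ be the density $\lim_{\rho\to0}\rho^{4-n}\int_{B_\rho(p)}|F|^2$, up to a constant factor fixed in §2. A set of dimension at most $-1$ is understood to be empty.

**Theorem 1.** *Let $S$ be a smooth submanifold of dimension $m\le n-5$. Suppose that $|F|\le C\operatorname{dist}(\cdot,S)^{-2}$ near each point of $S$. Then $A$ is $m$-cylindrical, with axis $T_pS$, at every $p\in S$ outside a set $E$ with the following properties.*

*(a) $\dim_{\mathcal H}E\le m-1$.*

*(b) $E$ contains no point at which $\Theta|_S$ is continuous. The continuity points form an open dense subset of $S$, on which $\Theta$ is locally constant.*

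*At points of $S\setminus E$ with integrable link, (1.1) holds with $\rho^\alpha$ in place of $|\log\rho|^{-\alpha}$.*

No minimality, stability or stationarity is assumed. For $m=0$ we recover both main theorems of [Y]. If $\Theta$ is constant along $S$, the tangent cone is unique at every point. Part (a) also holds for an analytic subvariety $S$ of real dimension $m\le n-5$: remove its lower-dimensional strata and apply the theorem.

For the second theorem, use the norm $|F|^2=\sum_{i<j}|F_{ij}|^2$ and the stress–energy tensor
$$T(v,w)=|F|^2g(v,w)-2\langle\iota_vF,\iota_wF\rangle .$$
The connection is *stationary* if $F\in L^2_{\rm loc}(M)$ and $\int\langle T,\nabla V\rangle=0$ for all smooth compactly supported vector fields $V$.

Call $p$ *$m$-tame* if the following holds. Whenever $\rho_i\to0$ and $\mu_{p,\rho_i}$ converges to a measure invariant under translation by an $m$-plane $L$, the $A_{p,\rho_i}$ are eventually defined, with uniformly bounded curvature, on each compact subset of $\mathbb R^n\setminus L$.

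**Theorem 2.** *Let $A$ be stationary and $0\le m\le n-5$. Outside a set of Hausdorff dimension at most $m-1$, $A$ is $m$-cylindrical at every $m$-tame point, with rate $\rho^\alpha$ if the link is integrable.*

**Corollary 3.** *Let $n\ge5$, and let $A$ be stationary and admissible as in [TT]: the bundle extends over $M$, and $\mathcal H^{n-4}(S)$ is locally finite. Extend $A$ across its removable singularities. Then, outside a set of Hausdorff dimension at most $n-6$, at every point either $A$ is $(n-5)$-cylindrical, or some tangent measure is not absolutely continuous.*

The second alternative is curvature concentration. It is excluded at $p$ if $\sup_{\rho\le\rho_0}\rho^{2s-n}\int_{B_\rho(p)}|F|^s<\infty$ for some $s>2$.

For $m\ge1$ we make no claim at the exceptional points. Our bound on the exceptional set is a full dimension smaller than an almost-everywhere statement would give.

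**Codimension five is sharp in Theorem 1.** Let $\vartheta$ be the Maurer–Cartan form of $\mathbb S^3=SU(2)$. The connection $f(\log r)\vartheta$ on $\mathbb R^m\times(\mathbb R^4\setminus0)$ is Yang–Mills if $f''=4f(1-f)(1-2f)$. This equation has nonconstant periodic solutions near $f=\frac12$; compare [CJN]. For these, $r^4|F|^2=c\,(f'^2+4f^2(1-f)^2)$ is a nonconstant periodic function of $\log r$. So the curvature bound holds, but the blow-up limit is non-unique at every point of the axis.

### Method

Section 3 combines the first variation formula with the Łojasiewicz inequality on spherical slices. This idea goes back to Simon [S2]. Section 4 shows that it suffices to have the resulting inequality at a positive proportion of scales. At each scale, the points where it fails lie locally near an $(m-1)$-plane. Counting patterns of good and bad scales, as Cheeger and Naber do in [CN], then gives the dimension bound in §5. Section 6 proves Theorem 1(b) by a weighted blow-up argument and a Liouville theorem.

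## 2. Preliminaries

### 2.1 Quoted results

**(U) Compactness** ([U]; [Y, §1.1]). Yang–Mills connections for smoothly converging metrics, with locally uniformly bounded curvature, have locally uniform bounds on all $\nabla^lF$. A subsequence converges smoothly on compact sets modulo bundle isomorphisms. Smooth limits modulo gauge are unique, even for $C^0$ convergence, because the gauge transformations involved are then bounded in $C^1$.

**(Ł) Łojasiewicz–Simon inequality** ([S1]; [Y, §3.3]; [FM]). Let $\mathcal E$ be the Yang–Mills energy on $\mathbb S^{k-1}$ and $\Gamma$ a smooth critical point. There are $\kappa\in[1,2)$ and $C$ such that
$$|\mathcal E(\Gamma')-\mathcal E(\Gamma)|^\kappa\le C\|d_{\Gamma'}^*F_{\Gamma'}\|_{L^2}^2$$
for all $\Gamma'$ sufficiently $C^3$-close to $\Gamma$. If $\Gamma$ is integrable, one can take $\kappa=1$ ([S3, §3.14], applied in the Coulomb slice).

**(P) Monotonicity** [P]. For a stationary connection, $\rho^{4-n}\int_{B_\rho(q)}|F|^2$ is bounded, locally uniformly in $q$, for small $\rho$.

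**(TT) Small-energy regularity** ([TT, Theorem 1.1] and the remarks after it). A stationary admissible connection with sufficiently small scaled energy on a ball extends smoothly, after a gauge transformation, over a smaller concentric ball, with uniform estimates. We use this only for Corollary 3.

### 2.2 First variation

**Lemma 2.1.** *Under the hypotheses of Theorem 1, the bound in (P) holds for $q\in S$. Moreover, $\int\langle T,\nabla V\rangle=0$ for every smooth compactly supported $V$ that is tangent to $S$ along $S$.*

*Proof.* Put $d=\operatorname{dist}(\cdot,S)$. The bound follows by integrating $d^{-4}$, since $k\ge5$. Off $S$ we have $\operatorname{div}T=0$, so
$$\int_{d>\varepsilon}\langle T,\nabla V\rangle=-\int_{d=\varepsilon}T(V,\nabla d).\tag{2.1}$$
For bounded $V$ the right side is $O(\varepsilon^{k-5})$. This settles $k\ge6$.

Let $k=5$. Near $S$ we have $\nabla^2d=d^{-1}P+O(1)$, where $P$ is an orthogonal projection of rank four with $P\nabla d=0$. Let $\{v_j\}$ be an orthonormal basis of $\ker P$. The sum of $|\iota_vF|^2$ over a full orthonormal basis is $2|F|^2$, so
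$$\langle T,P\rangle=2\sum_j|\iota_{v_j}F|^2\ge2|\iota_{\nabla d}F|^2 .$$
Apply (2.1) to $\zeta\nabla d$, where $\zeta\ge0$ is a cutoff supported in a tubular neighbourhood. This gives $\int\zeta d^{-1}|\iota_{\nabla d}F|^2<\infty$. Hence $\int_{d=\varepsilon_i}\zeta|\iota_{\nabla d}F|^2\to0$ for some $\varepsilon_i\to0$.

If $V$ is tangent to $S$, then $\langle V,\nabla d\rangle=O(d)$. Therefore
$$|T(V,\nabla d)|\le Cd|F|^2+C|F||\iota_{\nabla d}F|.$$
Take $\zeta=1$ near $S\cap\operatorname{spt}V$. By Cauchy–Schwarz, the right side of (2.1) tends to zero along $\varepsilon_i$. ∎

### 2.3 A common setting

The theorems are local, so we work in a small chart where $g$ is nearly Euclidean.

- For Theorem 1, choose the chart so that $S$ is $\Sigma:=\mathbb R^m\times0$.
- For Theorem 2, put $\Sigma:=\mathbb R^n$.

From now on, all centres of rescaling and all axes lie in $\Sigma$. "Tame" means $m$-tame with respect to planes $L\subset\Sigma$. In Theorem 1 the only such plane is $\Sigma$, so every point of $S$ is tame by the curvature bound.

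Gram–Schmidt gives linear isometries $\Lambda_q:\mathbb R^n\to(\mathbb R^n,g(q))$ that depend smoothly on $q$, preserve $\Sigma$, and satisfy $\|\Lambda_q^{\pm1}\|\le2$. Define $A_{q,\rho}$ using the map $X\mapsto q+\rho\Lambda_qX$. It is Yang–Mills for a metric that is $O(\rho)$-close to the Euclidean metric in every $C^l(B_R)$. All norms below are Euclidean.

By (P) or Lemma 2.1, $\mu_{q,\rho}(B_R)\le CR^{n-4}$. Thus, for a fixed smooth compactly supported $V$ tangent to $\Sigma$, the curvature $F=F_{q,\rho}$ satisfies
$$\int|F|^2\operatorname{div}V-2\sum_i\int\langle\iota_{\partial_iV}F,\iota_{\partial_i}F\rangle=O(\rho),\tag{2.2}$$
uniformly in $q$.

Let $\psi\in C_c^\infty(\mathbb R^n)$. Scaling gives $\rho\partial_\rho\mu_{q,\rho}(\psi)=-\mu_{q,\rho}((n-4)\psi+X\cdot\nabla\psi)$. Taking $V=\psi X$, and then $V=\psi v$ with $v\in\Sigma$, we obtain
$$\rho\partial_\rho\mu_{q,\rho}(\psi)=-2\int\langle\iota_XF,\iota_{\nabla\psi}F\rangle+O(\rho),\tag{2.3}$$
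$$\mu_{q,\rho}(\partial_v\psi)=2\int\langle\iota_vF,\iota_{\nabla\psi}F\rangle+O(\rho).\tag{2.4}$$

Fix a smooth nonincreasing $\phi$ on $[0,\infty)$ with $\phi=0$ on $[1,\infty)$ and $\phi'\le-1$ on $[0,\frac14]$. Put $\theta(q,\rho)=\mu_{q,\rho}(\phi(|X|^2))$. By (2.3), for a suitable constant $C_0$,
$$\rho\partial_\rho\big(\theta(q,\rho)+C_0\rho\big)\ge\rho+4\int_{B_{1/2}}|\iota_XF_{q,\rho}|^2.\tag{2.5}$$
Define
$$\Theta(q)=\lim_{\rho\to0}\theta(q,\rho),\qquad e(q,\rho)=\theta(q,\rho)+C_0\rho-\Theta(q),\qquad W(q,\rho)=e(q,100\rho)-e(q,\rho).$$
The excess $e$ is positive, increases with $\rho$, and tends to zero as $\rho\to0$. Integrating (2.5) over $[50\rho,100\rho]$ gives
$$\rho+\int_{B_{25}}|\iota_XF_{q,\rho}|^2\le C\,W(q,\rho).\tag{2.6}$$

By (2.3) and (2.5), $\mu_{q,t\rho}-\mu_{q,\rho}\to0$ weakly as $\rho\to0$, for each fixed $t$. So tangent measures are homogeneous of degree $n-4$, and $\Theta$ is a constant multiple of the usual density.

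Since $\theta(\cdot,\rho)$ is continuous, $\Theta$ is upper semicontinuous. Also,
$$q_i\to p,\quad\Theta(q_i)\to\Theta(p),\quad\rho_i\to0\quad\Longrightarrow\quad e(q_i,\rho_i)\to0.\tag{2.7}$$
Indeed, $\limsup e(q_i,\rho_i)\le\lim e(q_i,\rho)=e(p,\rho)$ for every fixed $\rho$.

### 2.4 Frames

Let $L$ be an $m$-plane with orthonormal basis $\partial_1,\dots,\partial_m$. Write $\iota_a=\iota_{\partial_a}$, and let $x$ also denote the vector field $(0,x)$. For a connection $A'$ with curvature $F'$, put
$$D_R(A',L)=\int_{B_R}\Big(|\iota_xF'|^2+\sum_{a=1}^m|\iota_aF'|^2\Big).$$

A *$(\delta,\rho)$-frame at $p$* is a list $q_0=p,q_1,\dots,q_m$ in $\Sigma\cap\overline{B_\rho(p)}$ such that each $q_a$, $a\ge1$, is at distance at least $\delta\rho$ from the affine span of its predecessors. The *plane* of the frame is the span $L$ of the vectors $v_a=\Lambda_p^{-1}(q_a-p)/\rho$.

For such a frame, $R\ge1$ and $R\rho$ small,
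$$D_{4R}(A_{p,\rho},L)+\rho\le C_{R,\delta}\sum_{a=0}^mW(q_a,R\rho).\tag{2.8}$$
To see this, note that (2.6) at $q_a$ bounds $\int_{B_{4R}}|\iota_{X-v_a}F_{p,\rho}|^2$. Now use $v_a=X-(X-v_a)$ and $x=X-y$. Each unit vector of $L$ is a combination of the $v_a$ with coefficients bounded by $C_\delta$.

## 3. A Łojasiewicz inequality near a cylinder

For a 1-form $w$ with values in the adjoint bundle, define in Cartesian components
$$(\mathcal Jw)_j=\sum_l\nabla_l\nabla_lw_j+2\sum_l[w_l,F_{lj}].$$

**Lemma 3.1.** *Consider a connection on a bounded open set $U$, with $|F|\le C$. Suppose it is Yang–Mills for a metric that is $O(s)$-close to the Euclidean one in every $C^l$, where $s$ is small. Let $w=\iota_VF$, where $V$ is a constant unit vector or $V=X$. Then on each $U'\Subset U$ we have $\mathcal Jw=O(s)$, with all covariant derivatives, and*
$$\sup_{U'}|\nabla^lw|\le C_l\big(\|w\|_{L^2(U)}+s\big).$$

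*Proof.* By (U) and the Yang–Mills equation, $\sum_i\nabla_iF_{ij}=O(s)$ locally, with all derivatives. Differentiating the Bianchi identity gives
$$\sum_l\nabla_l\nabla_lF_{ij}+2\sum_l[F_{il},F_{lj}]=O(s).$$
Contract with $V^i$. For $V=X$, the only extra term is $2\sum_i\nabla_iF_{ij}=O(s)$. The last assertion is the interior elliptic estimate in the local gauges given by (U). ∎

A *cylindrical sequence* is a sequence $A_i=A_{q_i,\rho_i}$ with $\rho_i\to0$ such that, for $L=\mathbb R^m\times0$:

- on each compact subset of $\mathbb R^n\setminus L$, the $A_i$ are eventually defined, with uniformly bounded curvature;
- $D_R(A_i,L)\to0$ for every $R$.

When $\Sigma=\mathbb R^n$, we allow the $A_i$ to be pulled back first by a convergent sequence of rotations. We say that $p$ *splits* if there is a cylindrical sequence with all $q_i=p$.

The *slice* $A^{y,r}$ of a connection $A$ is its pullback to $\mathbb S^{k-1}$ under $\omega\mapsto(y,r\omega)$.

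**Lemma 3.2.** *Every cylindrical sequence has a subsequence that converges smoothly off $L$, modulo gauge, to a cylinder $\pi^*\Gamma$. Along this subsequence,*
$$|\theta(q_i,\rho_i)-c_0\mathcal E(\Gamma)|^\kappa\le C\big(D_4(A_i,L)+\rho_i\big).$$
*Here $\kappa$ is the exponent in (Ł) for $\Gamma$, and $c_0$ depends only on $n,m,\phi$.*

*Proof.* Write $\varepsilon_i=D_4(A_i,L)+\rho_i$ and $F=F_{A_i}$.

*Step 1: the slices.* By (U), a subsequence converges to a connection whose curvature is annihilated by $\iota_x$ and by all $\iota_a$. The fibres of $\pi$ are half-spaces, and parallel transport along them identifies the limit with a pullback $\pi^*\Gamma$.

Consider a sphere $\{y\}\times r\mathbb S^{k-1}$ with $|y|\le1$ and $1\le r\le2$. The intrinsic divergence of the restriction of $F$ to this sphere is the tangential part of
$$\operatorname{div}F-\nabla_r\iota_{\partial_r}F-\sum_a\nabla_a\iota_aF,$$
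plus a constant multiple of $r^{-1}\iota_{\partial_r}F$, which comes from the second fundamental form. We have $r\iota_{\partial_r}F=\iota_XF-\sum y_a\iota_aF$. So Lemma 3.1 bounds this divergence by $C\varepsilon_i^{1/2}$.

It follows that $\Gamma$ is Yang–Mills. The slices converge to $\Gamma$ smoothly, uniformly in $(y,r)$, so (Ł) gives
$$|\mathcal E(A_i^{y,r})-\mathcal E(\Gamma)|\le C\varepsilon_i^{1/\kappa}\qquad(|y|\le1,\ 1\le r\le2).\tag{3.1}$$

*Step 2: moving the weight away from the axis.* Let $f=\phi(|y|^2+r^2)$. Choose $\chi\in C_c^\infty((1,2))$ with $\int\chi(r)r^{k-5}dr=1$, and define
$$\tilde f(y,r)=\chi(r)\int_0^\infty f(y,s)s^{k-5}ds,\qquad h(y,x)=\int_0^1(f-\tilde f)(y,t|x|)\,t^{k-5}dt.$$
These integrals converge because $k\ge5$. The function $h$ is smooth and rotation invariant in $x$. It equals $r^{4-k}\int_0^r(f-\tilde f)s^{k-5}ds$. Hence it is supported in $\{|y|\le1,\ r\le2\}$ and satisfies
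$$(k-4)h+r\partial_rh=f-\tilde f.$$

The field $V=hx$ is tangent to $\Sigma$. For this field, (2.2) reads
$$\int(f-\tilde f)|F|^2=2\int\langle\iota_xF,\iota_{\nabla h}F\rangle-2\int h\sum_a|\iota_aF|^2+O(\rho_i).$$
Now $\nabla h=\sum_a(\partial_ah)\partial_a+(r^{-1}\partial_rh)\,x$, and these coefficients are bounded. So the right side is $O(\varepsilon_i)$.

*Step 3.* On the support of $\tilde f$, the difference between $|F|^2$ and $r^{-4}|F_{A_i^{y,r}}|^2$ is at most $|\iota_xF|^2+\sum_a|\iota_aF|^2$. Therefore
$$\theta(q_i,\rho_i)=\int f|F|^2=\iint\tilde f(y,r)\,\mathcal E(A_i^{y,r})\,r^{k-5}dr\,dy+O(\varepsilon_i).$$
Insert (3.1) and put $c_0=\iint\tilde f\,r^{k-5}dr\,dy$. ∎

**Proposition 3.3.** *Let $p$ be tame and $0<\delta<1$. There is an integer $N\ge2$ with the following property. Suppose that $\rho\le1/N$ and that $q_0,\dots,q_m$ is a $(\delta,\rho)$-frame at $p$ with $|\Theta(q_a)-\Theta(p)|\le1/N$ for all $a$. Then $p$ splits, and*
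$$e(p,\rho)^\kappa\le N\sum_{a=0}^mW(q_a,\rho),\qquad\kappa=2-1/N.\tag{3.2}$$
*If $A$ is $m$-cylindrical at $p$ with integrable link, the same holds with $\kappa=1$.*

*Proof.* Suppose the conclusion fails for every $N=i$, with scales $\rho_i$, frames $(q_a^i)$ and planes $L_i$. By (2.7) and (2.8), $D_R(A_{p,\rho_i},L_i)\to0$ for every $R$.

Pass to a subsequence with $L_i\to L_\infty$ and $\mu_{p,\rho_i}\to\mu$. By (2.4), $\mu$ is $L_\infty$-invariant. Tameness gives curvature bounds off $L_\infty$. After rotating $L_i$ to $\mathbb R^m\times0$, we have a cylindrical sequence. So $p$ splits.

Letting $i\to\infty$ in Lemma 3.2 shows that $c_0\mathcal E(\Gamma)=\Theta(p)$. That lemma and (2.8) then give
$$e(p,\rho_i)^{\kappa(\Gamma)}\le C\sum_aW(q_a^i,\rho_i).$$
For large $i$ we have $e(p,\rho_i)\le1$, $\kappa(\Gamma)\le2-1/i$ and $C\le i$. Thus (3.2) holds, a contradiction.

Under the last hypothesis, $\Gamma$ is the given integrable link, up to gauge and rotation. The same argument then applies with $\kappa(\Gamma)=1$. ∎

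## 4. A positive proportion of good scales suffices

The *lower density* of $J\subset\mathbb N$ is $\liminf_{\ell\to\infty}|J\cap[1,\ell]|/\ell$.

**Lemma 4.1.** *Suppose $p$ is tame and splits. Let $0<\delta\le\frac1{100}$, $\eta>0$ and $1\le\kappa<2$. Suppose that*
$$\eta\,e(p,\delta^j)^\kappa\le W(p,\delta^j)+\delta^{\eta j}$$
*for all $j$ in a set $J$ of positive lower density. Then $A$ is $m$-cylindrical at $p$. If $\kappa=1$, the rate is $\rho^\alpha$.*

*Proof.* The sequence $b_j=e(p,\delta^j)+\delta^{\eta j}$ decreases, and $b_{j-1}-b_j\ge cb_j^\kappa$ for large $j\in J$.

Suppose first that $\kappa>1$. For large $j\in J$, the increment $b_j^{1-\kappa}-b_{j-1}^{1-\kappa}$ is bounded below by a positive constant:

- if $b_{j-1}\le2b_j$, it is at least $(\kappa-1)2^{-\kappa}c$, by the mean value theorem;
- otherwise it is at least $(2^{\kappa-1}-1)b_{j-1}^{1-\kappa}$.

All other increments are nonnegative. Hence $b_j\le Cj^{-1/(\kappa-1)}$. Since $\kappa<2$, this gives
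$$e(p,\rho)\le C|\log\rho|^{-1-2\alpha}$$
for some $\alpha>0$. If $\kappa=1$, then $b_j\le b_{j-1}/(1+c)$ for large $j\in J$, and we get $e(p,\rho)\le C\rho^{2\alpha}$.

Put $\omega_R(s)=s+\|\iota_XF_{p,s}\|_{L^2(B_R)}$. By (2.5) and scaling, $\int_0^\rho\omega_R^2\,ds/s\le C_R\,e(p,2R\rho)$. Apply Cauchy–Schwarz on the intervals $2^l|\log\rho|\le|\log s|\le2^{l+1}|\log\rho|$ and sum over $l\ge0$. The result is
$$\int_0^\rho\omega_R(s)\frac{ds}s\le C_R|\log\rho|^{-\alpha}.\tag{4.1}$$
If $\kappa=1$, use unit intervals in $\log s$ instead, which gives the bound $C_R\rho^\alpha$.

By (2.3) and (4.1), $\mu_{p,\rho}$ converges as $\rho\to0$. Since $p$ splits, (2.4) shows that the limit is invariant under the axis $L$ of a limiting cylinder. Tameness now applies to every sequence of scales. So on each compact subset of $\mathbb R^n\setminus L$, the $A_{p,\rho}$ are defined with uniformly bounded curvature for all small $\rho$.

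Let $U=\{R^{-1}<|X|<R,\ |x|>|X|/R\}$. Use radial parallel transport to identify the bundle over the truncated cone $\bigcup_{s\le s_0}sU$ with a pullback from its spherical cross-section. In this gauge,
$$s\partial_sA_{p,s}=\iota_XF_{p,s}\quad\text{on }U.$$
By Lemma 3.1, every covariant derivative of the right side is $O(\omega_{2R}(s))$.

Integrate, using (4.1), and induct on $l$. At each step, a $C^{l-1}$ bound on $A_{p,s}$ makes its covariant $C^l$ norm equivalent to a fixed one. Thus $A_{p,\rho}$ converges in every $C^l(U)$ at the stated rate. By (U), the limit is gauge equivalent to the limiting cylinder. ∎

## 5. The dimension of the exceptional set

**Lemma 5.1.** *Let $m\ge1$ and $0<\delta<1$. Let $Y\subset\mathbb R^n$ be bounded, and assign a set $J(q)\subset\mathbb N$ to each $q\in Y$. Suppose that, for every $j\ge j_0$, each subset of $\{q\in Y:j\notin J(q)\}$ of diameter at most $\delta^j$ lies within $\delta^{j+1}$ of an affine $(m-1)$-plane. Then*
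$$\dim_{\mathcal H}\{q\in Y:J(q)\text{ has lower density }0\}\le m-1+\frac{c_n}{|\log\delta|}.$$

*Proof.* A set of diameter at most $\delta^j$ can be divided into at most $C_n\delta^{-n}$ sets of diameter at most $\delta^{j+1}$. If it lies within $\delta^{j+1}$ of an $(m-1)$-plane, then $C_n\delta^{1-m}$ sets suffice.

Fix $\varepsilon>0$, an integer $\ell>j_0$, and a set of integers $I\subset[j_0,\ell)$ with $|I|\le\varepsilon\ell$. Consider the points with $J(q)\cap[j_0,\ell)=I$. Subdivide successively, using the first bound for $j\in I$ and the second for $j\notin I$. This covers these points by at most $C\,C_n^\ell\delta^{-(m-1+n\varepsilon)\ell}$ sets of diameter at most $\delta^\ell$. There are at most $2^\ell$ choices of $I$.

If $J(q)$ has lower density zero, then $q$ is covered in this way for infinitely many $\ell$. So the set of such points is $\mathcal H^t$-null whenever
$$\sum_\ell(2C_n)^\ell\delta^{(t-m+1-n\varepsilon)\ell}<\infty.$$
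Let $\varepsilon\to0$ and put $c_n=\log(2C_n)$. ∎

### Proof of Theorems 1(a) and 2

If $m=0$, the point $p$ alone is a frame at every scale. Proposition 3.3 and Lemma 4.1 then apply at every tame point. A second application gives the rate in the integrable case.

Let $m\ge1$ and fix $\delta\le\frac1{100}$. Choosing points one at a time proves the following.

(∗) *If $p\in Z\subset\Sigma$, $\operatorname{diam}Z\le\rho$, and $Z$ contains no $(\delta,\rho)$-frame at $p$, then $Z$ lies within $\delta\rho$ of an affine $(m-1)$-plane.*

Partition the tame points into countably many bounded sets $Y$ such that:

- one integer $N$ works in Proposition 3.3 for all points of $Y$;
- $\Theta$ oscillates by at most $1/N$ on $Y$;
- either every point of $Y$ splits, or none does.

*Suppose no point of $Y$ splits.* Then $Y$ contains no frame at scales $\rho\le1/N$. By (∗), Lemma 5.1 applies with $J(q)=\emptyset$. Hence $\dim_{\mathcal H}Y\le m-1+c_n/|\log\delta|$.

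*Suppose every point of $Y$ splits.* Put $\kappa=2-1/N$ and $\eta=1/(8N(m+1))$, and let
$$J(q)=\{j:\ W(q,\delta^j)\ge\eta\,e(q,\delta^j)^\kappa\}.$$
Let $\rho=\delta^j$ with $j$ large. Let $Z\subset Y$ be a nonempty set of diameter at most $\rho$, all of whose points satisfy $j\notin J(q)$. Choose $p\in Z$ with $2e(p,\rho)\ge\sup_Ze(\cdot,\rho)$. If $Z$ contained a frame at $p$, then (3.2) would give
$$e(p,\rho)^\kappa\le N\eta\sum_{a=0}^me(q_a,\rho)^\kappa\le4N(m+1)\eta\,e(p,\rho)^\kappa=\tfrac12e(p,\rho)^\kappa.$$
This is impossible because $e>0$.

By (∗), Lemma 5.1 applies. So $J(q)$ has positive lower density outside a subset of $Y$ of dimension at most $m-1+c_n/|\log\delta|$. Wherever the lower density is positive, $A$ is $m$-cylindrical by Lemma 4.1.

Thus the set of tame points at which $A$ is not $m$-cylindrical has dimension at most $m-1+c_n/|\log\delta|$. This set does not depend on $\delta$, so letting $\delta\to0$ gives the bound $m-1$.

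Finally, repeat the argument on the set of tame points where $A$ is $m$-cylindrical with integrable link, now with $\kappa=1$. This gives the rate $\rho^\alpha$ outside a further set of dimension at most $m-1$. ∎

### Proof of Corollary 3

Suppose all tangent measures at $p$ are absolutely continuous. Let $\mu_{p,\rho_i}\to\mu$, where $\mu$ is invariant under an $(n-5)$-plane $L$. By homogeneity, $\mu=dy\,dr\,d\sigma$ for a finite measure $\sigma$ on $\mathbb S^4$, and $\sigma$ has no atoms.

Hence $\mu(\overline{B_s(z)})=o(s^{n-4})$ as $s\to0$, for every $z\notin L$. By (TT), the $A_{p,\rho_i}$ are eventually smooth near $z$, with uniformly bounded curvature. So $p$ is $(n-5)$-tame, and Theorem 2 applies. ∎

## 6. Continuity points of the density

We now prove Theorem 1(b). Here $L=\Sigma=\mathbb R^m\times0$, and we may assume $m\ge1$.

Let $\mathbb H=\{(y,r):r>0\}$ carry the hyperbolic metric $r^{-2}(dy^2+dr^2)$, with distance $d_{\mathbb H}$ and base point $o=(0,1)$. For $P=(y,r)$,
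$$\exp d_{\mathbb H}(o,P)\le\frac{1+|y|^2+r^2}{r}\le(r+r^{-1})(1+|y|)^2.\tag{6.1}$$

### 6.1 A Liouville theorem

For $\lambda\in\mathbb R$, put $\beta=(k-2)/2\ge\frac32$ and $\nu=\sqrt{\lambda+\beta^2}$, with $\operatorname{Re}\nu\ge0$. Consider the equation
$$f_{rr}+\frac{k-1}rf_r+\Delta_yf=\frac\lambda{r^2}f.\tag{6.2}$$
Its $y$-independent solutions are spanned by $r^{-\beta\pm\nu}$, or by $r^{-\beta}$ and $r^{-\beta}\log r$ if $\nu=0$. We call $-\beta\pm\nu$ the *roots* of $\lambda$.

**Lemma 6.1.** *Let $f$ solve (6.2) on $\mathbb H$, with $|f|\le C(r+r^{-1})^C(1+|y|)^{1/2}$. Suppose there is $t<\beta+\operatorname{Re}\nu$ such that, for every Schwartz function $\psi$,*
$$\int f(y,r)\psi(y)\,dy=O(r^{-t})\quad\text{as }r\to0.$$
*Then $f$ is independent of $y$.*

*Proof.* Take the Fourier transform in $y$ and put $v=r^\beta\hat f$. Then
$$v_{rr}+r^{-1}v_r=(|\xi|^2+\nu^2r^{-2})v.$$
On $\{\xi\ne0\}$, therefore, $v=c_1K+c_2I$, where $K=K_\nu(|\xi|r)$ and $I=I_\nu(|\xi|r)$ are the modified Bessel functions. The coefficients are distributions in $\xi$, independent of $r$, and are given by Wronskians. In particular $c_2=r(Kv_r-vK_r)$.

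By interior estimates, $f_r$ also grows at most polynomially. As $r\to\infty$, $K$ and its derivatives decay exponentially, locally uniformly in $\xi\neq0$. So $c_2=0$.

As $r\to0$, the following hold in $C^\infty_{\rm loc}(\{\xi\ne0\})$, with $c\ne0$:

- if $\nu>0$, then $r^\nu K\to c|\xi|^{-\nu}$;
- if $\nu=0$, then $K/|\log r|\to1$;
- if $\nu$ is imaginary and nonzero, then $K=c(|\xi|r)^{-\nu}+\bar c(|\xi|r)^\nu+o(1)$.

By hypothesis, the pairing of $v$ with any test function is $o(r^{-\operatorname{Re}\nu})$. In each case this forces $c_1=0$.

Thus $\hat f(\cdot,r)$ is supported at the origin, and $f(\cdot,r)$ is a polynomial. It grows sublinearly, so it is constant. ∎

For a tuple $w=(w_0,w_1,\dots,w_m)$ of 1-forms with values in the adjoint bundle, define a function on $\mathbb H$ by
$$u[w](y,r)=\max_{|x|=r}\Big(r^2|w_0|^2+r^4\sum_{a=1}^m|w_a|^2\Big)^{1/2}.$$
Let $\Pi$ be the orthogonal projection onto $L^\perp$. For any connection, the tuple $w_0=\iota_xF$, $w_a=\iota_aF$ satisfies
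$$\nabla_aw_0=r\nabla_rw_a+w_a\circ\Pi+\nabla\big(w_0(\partial_a)\big).\tag{6.3}$$
This is the Bianchi identity $\nabla_aF_{ij}+\nabla_iF_{ja}+\nabla_jF_{ai}=0$ contracted with $x^i$.

**Lemma 6.2.** *For each cylinder $\pi^*\Gamma$ there is $\tau\in(0,\frac14)$ with the following property. Let $w$ be a smooth tuple on the cylinder that satisfies (6.3) and*
$$\mathcal Jw_a=0\ \ (1\le a\le m),\qquad\mathcal J\Big(w_0+\sum_ay_aw_a\Big)=0,\qquad u[w]\le\exp\big(\tau d_{\mathbb H}(o,\cdot)\big).$$
*Then $w_1=\dots=w_m=0$, and the Cartesian components of $rw_0$ are independent of $(y,r)$. In particular $u[w]$ is constant.*

*Proof.* In Cartesian components,
$$\mathcal J=\partial_r^2+\frac{k-1}r\partial_r+\Delta_y-r^{-2}\mathcal L.$$
Here $\mathcal L$ is a self-adjoint elliptic operator on $\mathbb R^n\otimes\mathrm{ad}$ over $\mathbb S^{k-1}$, with discrete spectrum bounded below. Since $\iota_aF=0$ on the cylinder, $\mathcal L$ preserves the splitting $L\oplus L^\perp$. On the first summand it is $\nabla_\Gamma^*\nabla_\Gamma\ge0$.

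By a *mode* of a form we mean its coefficient along an eigenfunction of $\mathcal L$. The modes of a form annihilated by $\mathcal J$ solve (6.2).

Non-real roots and double roots have real part $-\beta\le-\frac32$. So we can choose $\tau\in(0,\frac14)$ such that no root of an eigenvalue of $\mathcal L$, except possibly $-1$, has real part in $[-1-\tau,-1+\tau]$. By (6.1),
$$r|w_0|,\ \ r^2|w_a|\ \le\ (r+r^{-1})^\tau(1+|y|)^{1/2}.\tag{6.4}$$

*Step 1: the components along $L$ vanish.* For $a,b\le m$, the modes of $w_a(\partial_b)$ solve (6.2) with $\lambda\ge0$. Then $\beta+\nu\ge3>2+\tau$, so Lemma 6.1 shows that they are independent of $y$. Their roots lie outside $(-3,0)$, so (6.4) forces them to vanish.

It follows that $w_0(\partial_b)=(w_0+\sum y_aw_a)(\partial_b)$. Its modes therefore also solve (6.2) with $\lambda\ge0$, and they vanish for the same reason. Now (6.3) becomes
$$\partial_aw_0=\partial_r(rw_a).\tag{6.5}$$

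*Step 2: $w_a=0$.* Fix an eigenfunction, and let $f_0,f_a$ be the corresponding modes of $w_0,w_a$. For a Schwartz function $\psi$, (6.4) and (6.5) give
$$\partial_r\Big(r\int f_a\psi\,dy\Big)=-\int f_0\,\partial_a\psi\,dy=O(r^{-1-\tau})\qquad(r\to0).$$
Integrating from $r$ to $1$ yields $\int f_a\psi\,dy=O(r^{-1-\tau})$. Since $1+\tau<\beta$, Lemma 6.1 shows that $f_a$ is independent of $y$.

By (6.5), $f_0$ is then affine in $y$, and by (6.4) it is constant in $y$. Using (6.5) again, $rf_a$ is constant. It tends to zero as $r\to\infty$ by (6.4). So $f_a=0$.

*Step 3.* Now $\mathcal Jw_0=0$, and each mode $f_0$ is independent of $y$. By (6.4) and the choice of $\tau$, it is a multiple of $r^{-1}$. ∎

### 6.2 One centre suffices

**Proposition 6.3.** *Suppose $\Theta|_S$ is continuous at $p$. There is $N$ such that, for all $q\in S$ with $|q-p|\le1/N$ and all $\rho\le1/N$,*
$$D_4(A_{q,\rho},L)\le N\big(W(q,\rho)+\rho^{1/N}\big).$$

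*Proof.* We first note:

(∗∗) *If $q_i\to p$ in $S$ and $\rho_i\to0$, then $A_{q_i,\rho_i}$ is a cylindrical sequence.*

This follows from the curvature bound, together with (2.7) and (2.8) for the frames $q_i,\ q_i+\rho_i\partial_1,\dots,q_i+\rho_i\partial_m$.

Suppose the proposition fails. Then there are $q_i\to p$ and $\rho_i\to0$ such that $A_i=A_{q_i,\rho_i}$ satisfies
$$D_4(A_i,L)>i\big(W(q_i,\rho_i)+\rho_i^{1/i}\big).\tag{6.6}$$
We pass to subsequences freely. By (∗∗) and Lemma 3.2, $A_i$ converges to a cylinder $\pi^*\Gamma$. Let $\tau$ be given by Lemma 6.2 for $\Gamma$.

*Step 1: a weighted maximum.* Let $u_i=u[(\iota_xF_{A_i},\iota_1F_{A_i},\dots,\iota_mF_{A_i})]$. For a fixed small $r_0$, the curvature bound gives $u_i\le C$ on
$$\Omega_i=\{(y,r)\in\mathbb H:\ |y|^2+r^2\le(r_0/\rho_i)^2\}.$$
This set is closed and geodesically convex in $\mathbb H$. So
$$M_i=\max_{\Omega_i}\ u_i\exp\big(-\tau d_{\mathbb H}(o,\cdot)\big)$$
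is attained at some point $Q_i=(y_i,r_i)$. Put $\varepsilon_i=u_i(Q_i)\ge M_i$.

By (6.1), and since $4+2\tau<k$,
$$D_4(A_i,L)\le CM_i^2\int_{B_4}r^{-4-2\tau}\le CM_i^2.\tag{6.7}$$
With (6.6), this gives $M_i^2\ge c\rho_i^{1/i}$. As $u_i\le C$, it follows that
$$d_{\mathbb H}(o,Q_i)=o(|\log\rho_i|),\qquad\rho_i^{1/2}/\varepsilon_i\to0.\tag{6.8}$$
In particular, $\rho_i(|y_i|+r_i)\le\rho_i^{1/2}$ for large $i$. Maximality gives
$$u_i\le\varepsilon_i\exp\big(\tau d_{\mathbb H}(Q_i,\cdot)\big)\quad\text{on }\Omega_i,\tag{6.9}$$
$$u_i\le\varepsilon_i\exp\big(-\tau d_{\mathbb H}(Q_i,\cdot)\big)\quad\text{on the geodesic segment }[o,Q_i].\tag{6.10}$$

*Step 2: the link seen at $Q_i$ is again $\Gamma$.* Let $A_i'$ be the pullback of $A_i$ by $X\mapsto(y_i,0)+r_iX$. This map induces an isometry of $\mathbb H$ taking $o$ to $Q_i$. The function $u$ associated with $A_i'$ is the pullback of $u_i$ by this isometry. The connection $A_i'$ is Yang–Mills for a metric that is $O(\rho_i^{1/2})$-close to the Euclidean one in every $C^l(B_R)$.

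Put $q_i'=q_i+\rho_i\Lambda_{q_i}(y_i,0)$, so that $q_i'\to p$. Then $A_i'$ differs from $A_{q_i',\rho_ir_i}$ by linear maps that preserve $L$ and tend to the identity. By (∗∗), $A_i'$ converges smoothly off $L$ to a cylinder $\pi^*\Gamma'$. In particular, $\varepsilon_i\to0$.

Parametrize $[o,Q_i]$ by hyperbolic arclength, as $\gamma(s)$. Identify the bundles of the slices $A_i^{\gamma(s)}$ by parallel transport in $s$. Then $\partial_sA_i^{\gamma(s)}$ is the pullback of $\iota_{\dot\gamma}F_{A_i}$ to the unit sphere. The vector $\dot\gamma$ has Euclidean length $r$, and the pullback contributes another factor $r$. Thus
$$|\partial_sA_i^{\gamma(s)}|\le u_i(\gamma(s)).$$
By (6.10), the slices at $o$ and $Q_i$ differ by at most $\varepsilon_i/\tau$ in $C^0$, modulo gauge. They converge to $\Gamma$ and $\Gamma'$ respectively. By (U), $\Gamma'$ is gauge equivalent to $\Gamma$.

*Step 3: linearization.* Let
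$$w^i=\varepsilon_i^{-1}\big(\iota_xF_{A_i'},\iota_1F_{A_i'},\dots,\iota_mF_{A_i'}\big).$$
By (6.9), these tuples are locally uniformly bounded off $L$. By Lemma 3.1 and (6.8), they converge smoothly to a tuple $w$ on $\pi^*\Gamma$ that satisfies the hypotheses of Lemma 6.2, with $u[w](o)=1$. Hence $w_a=0$ for $a\ge1$, $w_0\ne0$, and $u[w]\equiv1$.

So $u_i/\varepsilon_i\to1$ uniformly on hyperbolic balls of fixed radius about $Q_i$. By (6.10), this forces $d_{\mathbb H}(o,Q_i)\to0$. Therefore $y_i\to0$ and $r_i\to1$.

It follows that $\varepsilon_i^{-1}|\iota_XF_{A_i}|\to|w_0|$ locally uniformly off $L$. By (2.6) and (6.7),
$$W(q_i,\rho_i)\ge c\,\varepsilon_i^2\ge c\,M_i^2\ge c'D_4(A_i,L).$$
This contradicts (6.6). ∎

### Proof of Theorem 1(b)

Let $p$ and $N$ be as in Proposition 6.3, and fix $q\in S$ with $|q-p|\le1/N$. Then $D_4(A_{q,\rho},L)\to0$ as $\rho\to0$. By scaling, the same holds for every $D_R$. So every sequence $A_{q,\rho_i}$ with $\rho_i\to0$ is cylindrical.

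Apply Lemma 3.2 and argue by contradiction, as in Proposition 3.3. This gives $\kappa\in[1,2)$ and $C$ such that, for all small $\rho$,
$$e(q,\rho)^\kappa\le C\big(D_4(A_{q,\rho},L)+\rho\big)\le C'\big(W(q,\rho)+\rho^{1/N}\big).$$
By Lemma 4.1, $A$ is $m$-cylindrical at $q$. If its link is integrable, the same argument applies with $\kappa=1$ and gives the rate $\rho^\alpha$.

Next we show that $\Theta$ is constant near $p$. Otherwise there are $q_i\to p$ with $t_i=|\Theta(q_i)-\Theta(p)|>0$, and $t_i\to0$ by continuity. By the first paragraph, we can choose $\rho_i$ so small that
$$D_4(A_{q_i,\rho_i},L)+\rho_i+|\theta(q_i,\rho_i)-\Theta(q_i)|\le t_i^2.$$
By (∗∗), Lemma 3.2 applies to this sequence, and its limit satisfies $c_0\mathcal E(\Gamma)=\Theta(p)$. The lemma then gives $t_i^\kappa\le Ct_i^2$ with $\kappa<2$, which is impossible.

Thus the set of continuity points is open, and $\Theta$ is locally constant on it. The set is dense by Baire's theorem, because $\Theta$ is upper semicontinuous. ∎
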